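\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\bn}{\mathbf n}
\newcommand{\bj}{\mathbf j}
\newcommand{\bl}{\mathbf l}
\newcommand{\bs}{\mathbf s}
\newcommand{\bz}{\mathbf 0}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title[Arithmetic means and the strong maximal theorem]{Second Order Arithmetic Means and the Noncommutative Strong Maximal Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
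We prove the conjecture of Conde-Alonso, Gonz\'alez-P\'erez and Parcet that the strong maximal operator of two noncommutative filtrations has weak type $L\log^2L$. We also show that bilateral almost uniform convergence of two-parameter martingales holds on no larger class, which answers a question of Gonz\'alez-P\'erez, Parcet and P\'erez Garc\'ia. The estimates are expressed through arithmetic means of generalized s-numbers: the first parameter costs one mean, each further parameter costs a mean of second order, and this is sharp for every distribution. With $d$ parameters, the largest rearrangement invariant classes for bilateral and for one-sided almost uniform convergence are $L\log^{2(d-1)}L$ and $L^2\log^{2(d-1)}L$.
\end{abstract}

\maketitle

\section{\bf Introduction}\label{S:1}

Averages over rectangles whose sides shrink independently have been studied since the work of Jessen, Marcinkiewicz and Zygmund \cite{JMZ35} and of Saks \cite{S35} in 1935. The averages of a function $f$ over the dyadic rectangles of $[0,1)^d$ form a $d$-parameter martingale. If $Mf$ is its maximal function, the classical theory can be summarized as follows.
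\begin{itemize}
\item[(i$'$)] $|\{Mf>\lambda\}|\le C\int \frac{|f|}{\lambda}\big(1+\log_+\frac{|f|}{\lambda}\big)^{d-1}$ (\cite{G74}, \cite{CF75}).
\item[(ii$'$)] The averages converge almost everywhere on $L\log^{d-1}L$, and on no larger Orlicz class (\cite{JMZ35}, \cite{S35}).
\item[(iii$'$)] The decreasing rearrangement of $Mf$ is dominated by the arithmetic mean of order $d$ of the rearrangement of $f$ (by iterating Doob's inequality).
\end{itemize}

In a von Neumann algebra there is no pointwise supremum. The set $\{Mf\le\lambda\}$ is replaced by a projection that compresses every term of the martingale to norm at most $\lambda$. Almost everywhere convergence is replaced by almost uniform (a.u.) or bilateral almost uniform (b.a.u.) convergence; see Section \ref{S:2}. For one parameter, Cuculescu \cite{C71} proved the weak type $(1,1)$ inequality and Junge \cite{J02} proved Doob's inequality in $L_p$. As $p\to1$ the best constant in the latter has order $(p-1)^{-2}$ instead of $(p-1)^{-1}$ \cite{JX05}. One therefore expects each additional parameter to cost two logarithms.

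Several results support this expectation. Hu \cite{H09} showed that the one-parameter maximal operator maps $L\log^2L$ to $L_1$. Hong and Sun \cite{HS18}, for ergodic averages, and Conde-Alonso, Gonz\'alez-P\'erez and Parcet \cite{CGP20}, for martingales, obtained b.a.u.\ convergence on $L\log^{2(d-1)}L$. For $d=2$, the analog of (i$'$) was proved in \cite[Theorem B3]{CGP20} with the exponent $2+\varepsilon$ for every $\varepsilon>0$. Gonz\'alez-P\'erez, Parcet and P\'erez Garc\'ia \cite{GPP24} then used the interpolation method of Cadilhac and Ricard \cite{CR22} to exclude every weak type that is $o(s\log^2s)$. Three questions remain.
\begin{itemize}
\item[(i)] Does the analog of (i$'$) hold with the exponent $2$ when $d=2$?
\item[(ii)] Is there an Orlicz class larger than $L\log^2L$ on which two-parameter martingales converge b.a.u.?
\item[(iii)] What takes the place of the mean of order $d$ in (iii$'$)?
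\end{itemize}
An affirmative answer to (i) was conjectured in the introduction of \cite{CGP20}. Both (i) and (ii) are recorded as open in \cite{GPP24}.

The answer to (i) is yes. The inequality holds with the exponent $2(d-1)$ for any $d$ filtrations of a semifinite algebra, commuting or not (Theorem \ref{T:upper}).

The answer to (iii) is the mean of order $2d-1$. It is an upper bound for all filtrations. Up to constants it is attained, for every distribution, both for the standard filtration of the hyperfinite factor and for operator-valued dyadic martingales (Theorem \ref{T:lower}). The classical bound survives in these two models exactly for the regular distributions (Corollary \ref{C:regular}).

The answer to (ii) is no, and this is our main result (Theorem \ref{T:main}). In both models, below \textit{every} integrable distribution outside $L\log^{2(d-1)}L$ there is a positive operator whose martingale stays unbounded after compression by any nonzero projection. The same construction shows that $L^2\log^{2(d-1)}L$ is the largest class for a.u.\ convergence. For $d=1$ this sharpens the theorem of Hong and Ricard \cite{HR24} that a.u.\ convergence can fail in $L_p$ for $p<2$. The exponent in the multiparameter ergodic theorem is optimal as well (Example \ref{E:ergodic}).

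The language of iterated means and the ratio of regularity come from the work of Kaftal and Weiss \cite{KW07} on second order arithmetic means in operator ideals, and our construction resembles one of theirs. They separate means of different orders by using step sequences. After a step the second order mean lags behind the first by a logarithm, and the steps are placed so far apart that the means start afresh at each one, a device they call ``resetting the clock'' \cite[Example 4.3 and Remark 4.4]{KW07}. Here a step is a multiple of a projection. In Section \ref{S:3} we determine the lag produced by a single step, and in Section \ref{S:4} we give each step its own window of time.

For the upper estimate, the treatment of a single step is a small change in a known extrapolation argument (Remark \ref{R:upper}). For divergence one needs more than the failure of a weak type inequality, because there are no level sets to which the Borel--Cantelli lemma could be applied. We attach to each step one test projection $P$ and show that $\tau(qP)$ is small for \textit{every} projection $q$ that controls the martingale (Corollary \ref{C:test}). These estimates are linear in $P$, so they can be added.

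The maps in Example \ref{E:ergodic} are Markov operators. We have not determined whether they can be replaced by automorphisms.

\section{\bf Preliminaries and notation}\label{S:2}

Let $\cM$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$. For $x\in L_1=L_1(\cM,\tau)$, let $\mu(x)$ be its generalized s-number function \cite{FK86}. Denote by $\cD$ the set of nonnegative, nonincreasing, right continuous, integrable functions on $(0,\infty)$, and by $\cD_1$ the set of those that vanish on $[1,\infty)$. For $\xi\in\cD$, one has $\mu(x)\le\xi$ if and only if $\tau(1_{(s,\infty)}(|x|))\le|\{\xi>s\}|$ for all $s>0$.

As in \cite{KW07}, we write $\xi_a(t):=\frac1t\int_0^t\xi$ for the \textit{arithmetic mean} and $\xi_{a^j}$ for its iterates, which may be infinite. They are nonincreasing, $\xi\le\xi_a\le\xi_{a^2}\le\cdots$, and by Tonelli's theorem
\begin{equation}\label{e:means}
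\xi_{a^{j+1}}(t)=\frac1{j!\,t}\int_0^t\xi(s)\log^j\frac ts\,ds .
\end{equation}
For the step $\xi=1_{(0,\delta)}$ and $t\ge\delta$, this gives $\xi_a(t)=\frac\delta t$ and $\xi_{a^2}(t)=\frac\delta t(1+\log\frac t\delta)$.

The number $d\ge1$ of parameters is fixed, and $c,C$ are positive constants that depend only on $d$ and may change from line to line. Set
\[
m:=2(d-1),\qquad \Phi(s):=s(1+\log_+s)^m,\qquad \rho(\xi):=\int_{\{\xi>1\}}\Phi(\xi).
\]
Then
\begin{equation}\label{e:delta2}
\Phi(\beta s)\le\Phi(\beta)\Phi(s)\qquad(\beta\ge1,\ s\ge0).
\end{equation}
When $\tau(1)=1$, the classes $L\log^mL$ and $L^2\log^mL$ are defined by $\tau(\Phi(|x|))<\infty$ and $\tau(\Phi(|x|^2))<\infty$.

A \textit{filtration} is a sequence $(E_n)_{n\ge0}$ of trace preserving conditional expectations onto an increasing sequence of von Neumann subalgebras. We use two published inequalities.
\begin{itemize}
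\item[(C)] (\cite{C71}) For $0\le y\in L_1$ there is a projection $q$ with $qE_n(y)q\le1$ for all $n$ and $\tau(1-q)\le\tau(y)$.
\item[(J)] (\cite{J02}; for the constant see \cite{JX05} and \cite[Theorem 3.1]{JX07}) There is an absolute constant $K_0\ge1$ with the following property. For $1<p\le2$ and $0\le y\in L_p$ there is $b\in L_p$ with $E_n(y)\le b$ for all $n$ and $\|b\|_p\le K_0(p-1)^{-2}\|y\|_p$.
\end{itemize}

Given $d$ filtrations $(E^{(\alpha)}_n)_n$, $1\le\alpha\le d$, put $E_\bn:=E^{(1)}_{n_1}\cdots E^{(d)}_{n_d}$ and
\[
\mm_t(x):=\inf\Big\{\sup_\bn\|qE_\bn(x)q\|\ \Big|\ q\text{ a projection},\ \tau(1-q)\le t\Big\}.
\]
If $\cM$ is commutative, $t\mapsto\mm_t(x)$ is the decreasing rearrangement of the strong maximal function.

We write $\bn\to\infty$ for $\min_\alpha n_\alpha\to\infty$. The family $E_\bn(x)$ converges \textit{b.a.u.} (resp., \textit{a.u.}) to a $\tau$-measurable operator $y$ if for every $\varepsilon>0$ there is a projection $q$ with $\tau(1-q)<\varepsilon$ and $\|q(E_\bn(x)-y)q\|\to0$ (resp., $\|(E_\bn(x)-y)q\|\to0$).

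Let $\cR=\bigotimes_{n\ge1}M_2$ be the hyperfinite II$_1$ factor. The lower estimates are proved in the following two \textit{models}, in each of which $\tau(1)=1$.
\begin{itemize}
\item[(A)] $\cM=\cR^{\otimes d}$, and $E^{(\alpha)}_n$ applies the normalized trace to the tensor positions after the $n$-th in the $\alpha$-th copy of $\cR$.
\item[(B)] $\cM=L_\infty([0,1)^d)\bar\otimes\cR$, and $E^{(\alpha)}_n$ averages over the dyadic intervals of length $2^{-n}$ in the $\alpha$-th variable.
\end{itemize}
In both models each $E_\bn$ is a conditional expectation, and $E_\bn(x)\to x$ in $L_1$ as $\bn\to\infty$.

\section{\bf Arithmetic means and single steps}\label{S:3}

We begin by comparing the functional $\rho$ with the mean of order $m+1=2d-1$.

\begin{lemma}\label{L:means}
Let $\xi\in\cD$ and $t,\lambda>0$.
\begin{itemize}
\item[(i)] If $\lambda\ge\xi_a(t)$, then $\rho(\xi/\lambda)\le Ct\,\xi_{a^{m+1}}(t)/\lambda$.
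\item[(ii)] $t\,\xi_{a^{m+1}}(t)/\lambda\le2^{m+1}\big(t+\rho(\xi/\lambda)\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $\xi(t)\le\lambda$, the set $\{\xi>\lambda\}$ lies in $(0,t)$. For $s<t$ we have $s\xi(s)\le t\xi_a(t)\le t\lambda$. Hence
\[
\rho(\xi/\lambda)\le\frac1\lambda\int_0^t\xi(s)\Big(1+\log\frac ts\Big)^m ds
=\frac t\lambda\sum_{j=0}^m\binom mj j!\,\xi_{a^{j+1}}(t)
\]
by (\ref{e:means}), and $\xi_{a^{j+1}}\le\xi_{a^{m+1}}$.

(ii) For $0<s<t$ put $u=\xi(s)/\lambda$ and $v=\log\frac ts$. Either $u\le e^{v/2}$, or else $u>1$ and $v<2\log u$. Thus
\[
uv^m\le e^{v/2}v^m+2^m\Phi(u)1_{\{u>1\}}.
\]
Now integrate over $(0,t)$, and use (\ref{e:means}) and $\int_0^te^{v/2}v^m\,ds=2^{m+1}m!\,t$.
\end{proof}

In particular, for $\xi\in\cD_1$ the condition $\int\Phi(\xi)<\infty$ says precisely that $\xi_{a^{2(d-1)}}$ is integrable on $(0,1)$.

The next definition and lemma are the versions for functions of \cite[Definition 3.1, Lemma 3.9(iii) and Corollary 3.10]{KW07}.

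\begin{definition}\label{D:r}
Let $\xi\ne0$ be nonnegative, nonincreasing and integrable near $0$. Its ratio of regularity is $r(\xi):=\xi_a/\xi$. We call $\xi$ regular if $r(\xi)$ is bounded near $0$.
\end{definition}

\begin{lemma}\label{L:r}
If $\xi_a$ is regular, then $\xi$ is regular.
\end{lemma}

\begin{proof}
For small $t$ let $u:=t\,r(\xi)(t)=\xi(t)^{-1}\int_0^t\xi$. Then $u\ge t$, and $u\to0$ as $t\to0$. We have
\[
u\xi_a(u)\le t\xi_a(t)+u\xi(t)=2t\xi_a(t),\qquad
u\xi_{a^2}(u)\ge\int_t^u\frac{t\xi_a(t)}s\,ds=t\xi_a(t)\log\frac ut .
\]
Therefore $r(\xi_a)(u)\ge\frac12\log r(\xi)(t)$.
\end{proof}

We now estimate the martingale of a single step, first from above. Write $E'_\bn:=E^{(2)}_{n_2}\cdots E^{(d)}_{n_d}$, which is the identity when $d=1$.

\begin{lemma}\label{L:step}
Let $e$ be a projection of finite trace and $k\in\mathbb N$. There is $0\le y\in L_1$ such that $E'_\bn(e)\le4^{-k}+y$ for all $\bn$ and $\tau(y)\le Ck^m\tau(e)$.
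\end{lemma}

\begin{proof}
Let $p=1+\frac1k$. Conditional expectations preserve order, so $d-1$ applications of (J) give $b\ge0$ with $E'_\bn(e)\le b$ for all $\bn$ and
\[
\tau(b^p)\le(K_0k^2)^{(d-1)p}\,\tau(e)\le(2K_0)^mk^m\tau(e).
\]
Here we used $p\le2$ and $k^{1/k}\le2$. If $s>4^{-k}$, then $s<4s^p$. By functional calculus $b\le4^{-k}+4b^p$, and we take $y=4b^p$.
\end{proof}

\begin{remark}\label{R:upper}
The choice $p=1+\frac1k$ is that of Yano's extrapolation theorem \cite{Y51}, which was used for noncommutative maximal operators in \cite{H09} and \cite{HS18}. The point here is to split off the constant $4^{-k}$ before adding the steps. This leads to a bound by $\tau(\Phi(x/\lambda))$ instead of an Orlicz norm.
\end{remark}

For the estimate from below we use a finite-dimensional example. Given $h\ge1$, let
\[
N=N(h):=\big\lceil h(1+\log h)^{d-1}\big\rceil,\qquad\Lambda:=\{1,\dots,N\}^d,
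\]
and let $D>N^d$ be a power of $2$. The \textit{block} with parameters $(h,D)$ is the algebra $\cB$ of $M_D$-valued functions of independent symmetric signs $\varepsilon_{\alpha,l}$ ($1\le\alpha\le d$, $1\le l\le N$), with its normalized trace $\tau$. For $\bj\in\{0,\dots,N\}^d$, let $F_\bj$ average over the signs $\varepsilon_{\alpha,l}$ with $l>j_\alpha$.

\begin{proposition}\label{P:block}
There are projections $e,P\in\cB$ and positive elements $w_\bj\in\cB$, $\bj\in\Lambda$, with the following properties.
\begin{itemize}
\item[(i)] $\tau(e)=1/D$, and the support of each $w_\bj$ has trace $1/D$.
\item[(ii)] $w_\bj\le4(F_\bj e+F_\bz e)$ and $w_\bj\le4(F_\bj e-F_\bz e)^2$.
\item[(iii)] $\tau(P)\ge c\,\Phi(h)/D$.
\item[(iv)] $P\le ChD\,\tau(P)\,N^{-d}\sum_{\bj\in\Lambda}w_\bj$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose orthonormal vectors $f_0$ and $f_\bl$, $\bl\in\Lambda$, in $\mathbb C^D$. Put $\varepsilon_\bl:=\prod_\alpha\varepsilon_{\alpha,l_\alpha}$ and
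\[
v:=N^{-d/2}\sum_{\bl\in\Lambda}\varepsilon_\bl f_\bl,\qquad u:=\frac{f_0+v}{\sqrt2},\qquad e:=uu^*.
\]
Averaging over the signs gives
\[
v_\bj:=F_\bj v=N^{-d/2}\sum_{\bl\le\bj}\varepsilon_\bl f_\bl,\qquad v_\bz=0.
\]
Let $w_\bj:=v_\bj v_\bj^*$. The vector $u$ has norm one and $v_\bj\ne0$ for $\bj\in\Lambda$, so (i) holds.

(ii) Let $u_\bj:=F_\bj u$. By Jensen's inequality, $u_\bj u_\bj^*\le F_\bj e$. Since $v_\bj=\sqrt2(u_\bj-u_\bz)$,
\[
w_\bj\le4(u_\bj u_\bj^*+u_\bz u_\bz^*)\le4(F_\bj e+F_\bz e).
\]
Next, $ef_0=\frac12(f_0+v)$. So the selfadjoint element $\Delta:=F_\bj e-F_\bz e$ satisfies $\Delta f_0=\frac12v_\bj$, and $\Delta^2\ge\Delta f_0f_0^*\Delta=\frac14w_\bj$.

(iii) and (iv). Identify the span of the $f_\bl$ with $(\mathbb C^N)^{\otimes d}$. Let $W$ be the diagonal unitary $f_\bl\mapsto\varepsilon_\bl f_\bl$ on this space, and let $U$ be the $N\times N$ matrix with $U_{lj}=1$ for $l\le j$ and $U_{lj}=0$ otherwise. Then $v_\bj=N^{-d/2}WU^{\otimes d}f_\bj$, and hence
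\begin{equation}\label{e:cov}
N^{-d}\sum_{\bj\in\Lambda}w_\bj=W\,(N^{-2}UU^*)^{\otimes d}\,W^*.
\end{equation}
The inverse of $UU^*$ maps $(z_l)$ to $(2z_l-z_{l-1}-z_{l+1})$, with the conventions $z_0=z_1$ and $z_{N+1}=0$. Its eigenvectors are $z_l=\cos((l-\frac12)\theta_j)$, where $\theta_j=\frac{(2j-1)\pi}{2N+1}$ and $1\le j\le N$. The corresponding eigenvalues are $4\sin^2(\theta_j/2)\le(\pi j/N)^2$. So the $j$-th eigenvalue of $N^{-2}UU^*$ is at least $(\pi j)^{-2}$.

Let $P_0$ project onto the span of the tensor products of these eigenvectors whose indices satisfy $j_1\cdots j_d\le N$. Let $R$ be its rank and put $P:=WP_0W^*$. Then $\tau(P)=R/D$, and by (\ref{e:cov})
\begin{equation}\label{e:P}
P\le\pi^{2d}N^2\cdot N^{-d}\sum_{\bj\in\Lambda}w_\bj .
\end{equation}
Counting only the indices with $j_1,\dots,j_{d-1}\le N^{1/d}$, we obtain
\[
R\ge\sum_{j_1,\dots,j_{d-1}\le N^{1/d}}\Big\lfloor\frac N{j_1\cdots j_{d-1}}\Big\rfloor
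\ge\frac N2\Big(\sum_{j\le N^{1/d}}\frac1j\Big)^{d-1}
\ge\frac N2\Big(\frac{1+\log N}{2d}\Big)^{d-1}.
\]
Since $h\le h(1+\log h)^{d-1}\le N\le2h(1+\log h)^{d-1}$, it follows that $R\ge c\,\Phi(h)$ and $N^2\le ChR$. The first inequality is (iii). The second, together with (\ref{e:P}), gives (iv).
\end{proof}

\begin{corollary}\label{C:test}
Let $\cB$ be embedded in $\cM$ so that the trace is preserved. Let $q,g\in\cM$ be projections, with $g$ commuting with $\cB$. Then
\[
\tau(qPg)\le Ch\,\tau(P)\max_{\bj\in\Lambda}\|q\,w_\bj g\,q\|.
\]
\end{corollary}

\begin{proof}
The element $w:=w_\bj g$ is positive and its support has trace at most $1/D$. Hence
\[
\tau(qw)=\tau(w^{1/2}qw^{1/2})\le\frac1D\|w^{1/2}qw^{1/2}\|=\frac1D\|qwq\|.
\]
Multiply Proposition \ref{P:block}(iv) by $g$ and apply the positive functional $\tau(q\,\cdot)$.
\end{proof}

\begin{remark}\label{R:block}
For $d=1$ the block is a relative of the triangular matrix examples in \cite{JX05} and \cite{HR24}. The matrix in (\ref{e:cov}) is, up to signs, the covariance of a discrete Brownian sheet. Bounding a width from below by such eigenvalues is Ismagilov's method \cite{I68}, and the index set of $P_0$ is the hyperbolic cross of approximation theory \cite{T86}. The size of the cross enters twice: it allows $N$ to exceed $h$ by the factor $\log^{d-1}h$, and it makes $R$ exceed $N$ by the same factor. This is why the classical exponent is doubled.
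\end{remark}

\section{\bf The strong maximal inequality}\label{S:4}

The conjecture of \cite{CGP20} is the case $d=2$, for tensor product filtrations, of part (ii) of the next theorem. The order of the proof, a majorant in $d-1$ parameters followed by a weak type inequality in the remaining one, is that of \cite{G74}, \cite{HS18} and \cite{CGP20}.

\begin{theorem}\label{T:upper}
Let $\cM$ be semifinite, with $d$ arbitrary filtrations. Let $x\in L_1$ and $\lambda,t>0$.
\begin{itemize}
\item[(i)] If $x\ge0$, there is a projection $q$ with $\sup_\bn\|qE_\bn(x)q\|\le3\lambda$ and $\tau(1-q)\le C\rho(\mu(x)/\lambda)$.
\item[(ii)] There is a projection $q$ with $\sup_\bn\|qE_\bn(x)q\|\le\lambda$ and
\[
\tau(1-q)\le C\,\tau\Big(\frac{|x|}\lambda\Big(1+\log_+\frac{|x|}\lambda\Big)^{2(d-1)}\Big).
\]
\item[(iii)] If $x\ge0$, then $\mm_t(x)\le C\,\mu(x)_{a^{2d-1}}(t)$.
\end{itemize}
\end{theorem}

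\begin{proof}
(i) We may assume that $\lambda=1$ and $\rho(\mu(x))<\infty$. Let $e_k:=1_{(2^{k-1},2^k]}(x)$ for $k\ge1$. Then $x\le1+\sum_k2^ke_k$, and the series converges in $L_1$. Let $y_k$ be given by Lemma \ref{L:step} for $e_k$ and $k$, and put $y:=\sum_k2^ky_k$. On $(2^{k-1},2^k]$ we have $\Phi\ge2^{k-1}(k\log2)^m$, so
\[
\tau(y)\le C\sum_k2^kk^m\tau(e_k)\le C\rho(\mu(x)).
\]
Moreover, for all $\bn$,
\[
E'_\bn(x)\le1+\sum_k2^k4^{-k}+y=2+y,
\]
and hence $0\le E_\bn(x)\le2+E^{(1)}_{n_1}(y)$. The projection given by (C) for $y$ and the first filtration has the required properties.

(ii) Write $x=x_0+ix_1-x_2-ix_3$, using the positive and negative parts of the real and imaginary parts of $x$. Then $\mu(x_l)(s)\le\mu(x)(s/2)$ by \cite[Lemma 2.5]{FK86}. Apply (i) to each $x_l$ with $\lambda/12$ in place of $\lambda$, take the infimum of the four projections, and use (\ref{e:delta2}).

(iii) Let $\xi=\mu(x)$. We may assume that $0<\xi_{a^{m+1}}(t)<\infty$. Put $\lambda=K\xi_{a^{m+1}}(t)$ with $K\ge1$. By Lemma \ref{L:means}(i), the projection in (i) satisfies $\tau(1-q)\le Ct/K$. This is at most $t$ for a suitable $K$ depending only on $d$.
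\end{proof}

\begin{remark}\label{R:ergodic}
Besides (C) and (J), the proof uses only that the maps are positive, unital and trace preserving. It therefore applies to products of the ergodic averages of $d$ such maps. In that case (C) is replaced by Yeadon's inequality \cite{Y77}, and (J) by \cite[Theorem 4.1]{JX07}.
\end{remark}

For the converse we assemble blocks into an operator whose s-numbers lie below a prescribed function. From now on $\cM$ is one of the models (A), (B).

Let $\xi\in\cD_1$, let $h_k\ge1$ ($k\ge0$) be given numbers, and put
\[
\delta_k:=|\{2^k<\xi\le2^{k+1}\}|.
\]
For each $k$ with $\delta_k>0$ choose a power of two $D>\max\{N(h_k)^d,1/\delta_k\}$, and take $\lfloor D\delta_k\rfloor$ copies of the block with parameters $(h_k,D)$. List all these blocks as $\cB_1,\cB_2,\dots$ in order of nondecreasing $k$. Let $k(i)$, $N_i$, $D_i$ be the data of $\cB_i$, and let $c_i:=2^{k(i)}$. Define
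\[
t_0:=0,\qquad s_i:=t_{i-1}+\log_2D_i,\qquad t_i:=s_i+N_i,\qquad\bs_i:=(s_i,\dots,s_i).
\]

We embed $\cB_i$ in $\cM$ as follows. The algebra $M_{D_i}$ occupies the tensor positions $t_{i-1}+1,\dots,s_i$ of $\cR$, of the first copy of $\cR$ in model (A). In model (A), the sign $\varepsilon_{\alpha,l}$ becomes $\operatorname{diag}(1,-1)$ in position $s_i+l$ of the $\alpha$-th copy. In model (B), it becomes the $(s_i+l)$-th Rademacher function of the $\alpha$-th variable.

Identify $\cB_i$ with its image, and let $\cA_i$ be the von Neumann algebra generated by all the other blocks. Different blocks occupy different positions, so $\cA_i$ commutes with $\cB_i$ and $\tau(bz)=\tau(b)\tau(z)$ for $b\in\cB_i$, $z\in\cA_i$. Call
\[
\Omega_i:=\{\bs_i+\bj\mid\bj\in\{0,\dots,N_i\}^d\}
\]
the $i$-th \textit{window}. For $\bn\in\Omega_i$, the map $E_\bn$ fixes the earlier blocks. On each later block it acts as the trace in model (A), and as $F_\bz$ in model (B). Thus $E_{\bs_i}$ maps $\cA_i$ into itself, and
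\begin{equation}\label{e:reset}
E_{\bs_i+\bj}(bz)=F_\bj(b)\,E_{\bs_i}(z)\qquad(b\in\cB_i,\ z\in L_1(\cA_i)).
\end{equation}
This identity resembles the resetting of the clock: during a window only one block moves.

Let $e_i,P_i\in\cB_i$ be the projections of Proposition \ref{P:block}. The $e_i$ commute, and in the abelian algebra that they generate we define
\[
x:=\sup_ic_ie_i ,
\]
with $x=0$ if there are no blocks.

\begin{lemma}\label{L:glue}
Let $q\in\cM$ be a projection and $\kappa>0$.
\begin{itemize}
\item[(i)] $0\le x\in L_1$ and $\mu(x)\le\xi$.
\item[(ii)] $\sum_i\tau(P_i)\ge c\sum_k\Phi(h_k)\delta_k$. Every finite sum $S$ of distinct $P_i$ satisfies $\tau(S^2)\le\tau(S)+\tau(S)^2$.
\item[(iii)] If $\|qE_\bn(x)q\|\le\kappa$ for all $\bn\in\Omega_i$, then
\[
\tau(qP_i)\le C\kappa\,\frac{h_{k(i)}}{c_i}\,\tau(P_i).
\]
\item[(iv)] If $\|E_\bn(x)q\|\le\kappa$ for all $\bn\in\Omega_i$, then
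\[
\tau(qP_i)\le C\Big(\kappa^2\,\frac{h_{k(i)}}{c_i^2}+\frac{\|\xi\|_1}{c_i}\Big)\tau(P_i).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By construction,
\begin{equation}\label{e:mass}
\frac{\delta_k}2\le\sum_{k(i)=k}\tau(e_i)\le\delta_k .
\end{equation}
Hence $\tau(1_{(s,\infty)}(x))\le\sum_{2^k>s}\delta_k\le|\{\xi>s\}|$ for every $s>0$.

(ii) The first claim follows from (\ref{e:mass}) and Proposition \ref{P:block}(iii). The second holds because $\tau(P_iP_l)=\tau(P_i)\tau(P_l)$ for $i\ne l$.

(iii) Since $c_ie_i\le x$, we have $c_iF_\bj e_i\le E_{\bs_i+\bj}(x)$ by (\ref{e:reset}). By Proposition \ref{P:block}(ii), the elements $w_\bj$ of $\cB_i$ satisfy $\|qw_\bj q\|\le8\kappa/c_i$. Apply Corollary \ref{C:test} with $g=1$.

(iv) Let $z:=\sup_{l\ne i}c_le_l\in L_1(\cA_i)$, so that $x=z+e_i(c_i-z)_+$. Put
\[
\Gamma:=E_{\bs_i}\big((c_i-z)_+\big)\in\cA_i,\qquad\Delta_\bj:=F_\bj e_i-F_\bz e_i .
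\]
By (\ref{e:reset}), $E_{\bs_i+\bj}(x)-E_{\bs_i}(x)=\Delta_\bj\Gamma$, and therefore $\|\Delta_\bj\Gamma q\|\le2\kappa$.

We have $0\le\Gamma\le c_i$ and $\tau(c_i-\Gamma)\le\tau(z)\le\|\xi\|_1$. So the projection $g:=1_{[c_i/2,c_i]}(\Gamma)$ satisfies $\tau(1-g)\le2\|\xi\|_1/c_i$. As $\Gamma$ commutes with $\cB_i$, Proposition \ref{P:block}(ii) gives
\[
w_\bj g\le4\Delta_\bj^2g\le16c_i^{-2}(\Delta_\bj\Gamma)^2 .
\]
Thus $\|qw_\bj gq\|\le64\kappa^2/c_i^2$, and Corollary \ref{C:test} bounds $\tau(qP_ig)$ by the first term of the claim. Finally,
\[
\tau(qP_i(1-g))\le\tau(P_i(1-g))=\tau(P_i)\tau(1-g),
\]
which is bounded by the second term.
\end{proof}

We can now show that Theorem \ref{T:upper} is sharp for each distribution separately. The second moment argument is that of Chung and Erd\H os \cite{CE52}.

\begin{theorem}\label{T:lower}
Let $\cM$ be one of the models (A), (B), and let $\xi\in\cD_1$.
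\begin{itemize}
\item[(i)] For every $\lambda>0$ there is $x\ge0$ with $\mu(x)\le\xi$ such that every projection $q$ with $\sup_\bn\|qE_\bn(x)q\|\le c\lambda$ satisfies
\[
\tau(1-q)\ge c\min\{1,\rho(\xi/\lambda)\}.
\]
\item[(ii)] For $0<t\le\frac1{10}$,
\[
c\,\xi_{a^{2d-1}}(t)\le\sup\{\mm_t(x)\mid x\ge0,\ \mu(x)\le\xi\}\le C\,\xi_{a^{2d-1}}(t).
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) By scaling we may take $\lambda=1$. Carry out the construction with $h_k=2^k$. By Lemma \ref{L:glue}(ii) and (\ref{e:delta2}),
\[
\sigma:=\sum_i\tau(P_i)\ge c\rho(\xi).
\]
If $\sup_\bn\|qE_\bn(x)q\|$ is at most a suitable constant depending only on $d$, then Lemma \ref{L:glue}(iii) gives $\tau(qP_i)\le\frac12\tau(P_i)$ for every $i$. For a finite sum $S$ of distinct $P_i$, the Cauchy--Schwarz inequality then yields
\[
\tfrac14\tau(S)^2\le\tau((1-q)S)^2\le\tau(1-q)\big(\tau(S)+\tau(S)^2\big).
\]
Letting $\tau(S)$ increase to $\sigma$, we obtain
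\begin{equation}\label{e:CE}
\tau(1-q)\ge\tfrac18\min\{1,\sigma\}.
\end{equation}

(ii) The upper bound is Theorem \ref{T:upper}(iii). For the lower bound, let $\xi\ne0$ and let $\lambda>0$ be any number with $K\lambda\le\xi_{a^{m+1}}(t)$. By Lemma \ref{L:means}(ii), $\rho(\xi/\lambda)\ge(2^{-m-1}K-1)t$. So if $K$ is large enough, depending only on $d$, the operator $x$ of part (i) has $\sigma\ge10t$. The right side of (\ref{e:CE}) then exceeds $t$. Hence every projection $q$ with $\tau(1-q)\le t$ has $\sup_\bn\|qE_\bn(x)q\|>c\lambda$, and $\mm_t(x)\ge c\lambda$.
\end{proof}

For $d=2$ the loss relative to the classical bound (iii$'$) is thus the ratio of regularity $r(\xi_{a^2})=\xi_{a^3}/\xi_{a^2}$.

\begin{corollary}\label{C:regular}
Let $\cM$ be one of the models, let $d\ge2$, and let $0\ne\xi\in\cD_1$ with $\xi_{a^d}$ finite. Then
\[
\sup\{\mm_t(x)\mid x\ge0,\ \mu(x)\le\xi\}=O(\xi_{a^d}(t))\qquad(t\to0)
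\]
if and only if $\xi$ is regular.
\end{corollary}

\begin{proof}
By Theorem \ref{T:lower}(ii), the condition is equivalent to $\xi_{a^{2d-1}}=O(\xi_{a^d})$ near $0$. If $\xi$ is regular, all its means are $O(\xi)$ near $0$, so the condition holds. Conversely, since $2d-1\ge d+1$, the condition implies that $\xi_{a^d}$ is regular. Now apply Lemma \ref{L:r} $d$ times.
\end{proof}

\section{\bf Almost uniform convergence}\label{S:5}

The convergence statements in the next theorem go back in substance to \cite{H09}, \cite{HS18} and \cite{CGP20}, and we include their short proof for completeness. The divergence statements answer question (ii).

\begin{theorem}\label{T:main}
Let $\cM$ be one of the models (A), (B), and let $\xi\in\cD_1$.
\begin{itemize}
\item[(i)] If $\int\Phi(\xi)<\infty$, then $E_\bn(x)\to x$ b.a.u.\ whenever $\mu(x)\le\xi$. Otherwise there is $x\ge0$ with $\mu(x)\le\xi$ such that
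\[
\limsup_{\bn\to\infty}\|qE_\bn(x)q\|=\infty\quad\text{for every projection }q\ne0 .
\]
\item[(ii)] If $\int\Phi(\xi^2)<\infty$, then $E_\bn(x)\to x$ a.u.\ whenever $\mu(x)\le\xi$. Otherwise there is $x\ge0$ with $\mu(x)\le\xi$ such that
\[
\limsup_{\bn\to\infty}\|E_\bn(x)q\|=\infty\quad\text{for every projection }q\ne0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
We treat both parts together. In (i) let $\nu=1$ and $\|y\|_q:=\|qyq\|$. In (ii) let $\nu=2$ and $\|y\|_q:=\|yq\|$.

\textit{Divergence.} Assume that $\int\Phi(\xi^\nu)=\infty$. By (\ref{e:delta2}), $\sum_k\Phi(2^{\nu k})\delta_k=\infty$. Choose numbers $\beta_k\ge1$ tending to infinity so slowly that still
\[
\sum_k\frac{\Phi(2^{\nu k})\,\delta_k}{\Phi(\beta_k)}=\infty,
\]
and put $h_k:=\max\{1,2^{\nu k}/\beta_k\}$. Then $h_k/2^{\nu k}\to0$, and $\sum_k\Phi(h_k)\delta_k=\infty$ by (\ref{e:delta2}).

Let $x$ be the operator of Lemma \ref{L:glue} for these $h_k$. Then $\mu(x)\le\xi$ and $\sum_i\tau(P_i)=\infty$. There are only finitely many blocks for each $k$, so $c_i\to\infty$. Also $s_i\to\infty$.

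Suppose that $\limsup_\bn\|E_\bn(x)\|_q<\kappa<\infty$ for some projection $q$. Then $\|E_\bn(x)\|_q\le\kappa$ on all but finitely many windows. By Lemma \ref{L:glue}(iii) if $\nu=1$, and by Lemma \ref{L:glue}(iv) if $\nu=2$,
\[
\tau(qP_i)/\tau(P_i)\to0 .
\]
Let $S_n:=\sum_{i\le n}P_i$. Since $\tau(S_n)\to\infty$, it follows that $\tau(qS_n)/\tau(S_n)\to0$. On the other hand, by Lemma \ref{L:glue}(ii),
\[
\Big|\frac{\tau(qS_n)}{\tau(S_n)}-\tau(q)\Big|\le\Big\|\frac{S_n}{\tau(S_n)}-1\Big\|_{L_2}\le\tau(S_n)^{-1/2}\to0 .
\]
Therefore $\tau(q)=0$, that is, $q=0$.

\textit{Convergence.} Assume that $\int\Phi(\xi^\nu)<\infty$. By passing to real and imaginary parts, it suffices to treat a selfadjoint $x$ with $\tau(\Phi(|x|^\nu))<\infty$. For selfadjoint $z\in L_\nu$,
\begin{equation}\label{e:KS}
\|E_\bn(z)\|_q^\nu\le\|qE_\bn(|z|^\nu)q\|.
\end{equation}
This follows from $-|z|\le z\le|z|$ if $\nu=1$, and from $E_\bn(z)^2\le E_\bn(z^2)$ if $\nu=2$.

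Fix $\varepsilon>0$ and $k\in\mathbb N$. Write $x=z_1+z_2+z_3$, where
\[
z_1:=x\,1_{(K,\infty)}(|x|),\qquad z_3:=E_{(n,\dots,n)}(x-z_1),\qquad z_2:=x-z_1-z_3 .
\]
As $K\to\infty$, $\tau(\Phi(2^{\nu k}|z_1|^\nu))\to0$ by (\ref{e:delta2}) and dominated convergence. For fixed $K$ we have $\|z_2\|\le2K$, and $z_2\to0$ in $L_1$ as $n\to\infty$. Hence $\tau(\Phi(2^{\nu k}|z_2|^\nu))\to0$ as well.

Choose $K$ and then $n$ large, and apply Theorem \ref{T:upper}(ii) to $|z_1|^\nu$ and $|z_2|^\nu$ with $\lambda=2^{-\nu k}$. By (\ref{e:KS}) we obtain a projection $q_k$ with $\tau(1-q_k)<\varepsilon2^{-k}$ and
\[
\|E_\bn(z_l)\|_{q_k}\le2^{-k}\qquad(l=1,2,\ \text{all }\bn).
\]
Since $E_\bn(z_l)\to z_l$ in $L_1$ and the unit ball of $\cM$ is closed in $L_1$, also $\|z_l\|_{q_k}\le2^{-k}$. When $\min_\alpha n_\alpha\ge n$ we have $E_\bn(z_3)=z_3$, and so $\|E_\bn(x)-x\|_{q_k}\le4\cdot2^{-k}$. Thus $q:=\bigwedge_kq_k$ satisfies $\tau(1-q)<\varepsilon$ and $\|E_\bn(x)-x\|_q\to0$.
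\end{proof}

Call a set $X\subset L_1$ \textit{solid} if $y\in X$ and $\mu(x)\le\mu(y)$ imply $x\in X$. Every symmetric space contained in $L_1$, and in particular every Orlicz space, is solid.

\begin{corollary}\label{C:largest}
Let $\cM$ be one of the models and let $X\subset L_1$ be solid.
\begin{itemize}
\item[(i)] $E_\bn(x)$ converges b.a.u.\ for every $x\in X$ if and only if $X\subset L\log^{2(d-1)}L$.
\item[(ii)] $E_\bn(x)$ converges a.u.\ for every $x\in X$ if and only if $X\subset L^2\log^{2(d-1)}L$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:main} to $\xi=\mu(y)$ for $y\in X$. The operators constructed there cannot converge in the stated sense to any limit. Indeed, a $\tau$-measurable limit is bounded on a projection of trace close to $1$, and intersecting it with the projection from the definition of convergence would give a nonzero $q$ with $\limsup_\bn\|E_\bn(x)\|_q<\infty$.
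\end{proof}

Finally we turn to ergodic averages. The class $L\log^{2(d-1)}L$ in the b.a.u.\ ergodic theorem of \cite{HS18} cannot be enlarged either. The passage from reversed martingales to ergodic averages is a form of a device of Neveu \cite{N64}.

\begin{example}\label{E:ergodic}
There are commuting, unital, completely positive, trace preserving maps $T_1,\dots,T_d$ on $\cR^{\otimes d}$ with the following property. Put $A_\bn:=\prod_\alpha\frac1{n_\alpha}\sum_{l=0}^{n_\alpha-1}T_\alpha^l$. For every $\xi\in\cD_1$ with $\int\Phi(\xi)=\infty$ there is $x\ge0$ with $\mu(x)\le\xi$ such that $\limsup_{\bn\to\infty}\|qA_\bn(x)q\|=\infty$ for every projection $q\ne0$.
\end{example}

\begin{proof}[Construction]
Let $G_n$ be the conditional expectation of $\cR$ that applies the normalized trace to the first $n$ tensor positions. Put $T:=\sum_{n\ge1}2^{-n}G_n$, and let $T_\alpha$ act as $T$ on the $\alpha$-th copy of $\cR$.

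Since $G_nG_{n'}=G_{\max\{n,n'\}}$, each $T^l$ with $l\ge1$ is a convex combination of the $G_n$. For $n\ge2$ and $2^{n-1}\le l<2^n$, the coefficient of $G_n$ is at least
\[
l\,2^{-n}(1-2^{1-n})^{l-1}\ge\tfrac12(1-2^{1-n})^{2^n}\ge\tfrac1{32}.
\]
Hence, for $x\ge0$ and $n_1,\dots,n_d\ge2$,
\begin{equation}\label{e:dom}
A_{(2^{n_1},\dots,2^{n_d})}(x)\ge64^{-d}\,G_\bn(x),\qquad G_\bn:=G_{n_1}\otimes\dots\otimes G_{n_d}.
\end{equation}

Now repeat the construction preceding Lemma \ref{L:glue} in model (A), but reverse the order of the positions $t_{i-1}+1,\dots,t_i$ for each $i$. The sign $\varepsilon_{\alpha,l}$ of $\cB_i$ is then in position $t_{i-1}+N_i+1-l$, and $M_{D_i}$ comes after the signs. For $n_\alpha=t_{i-1}+N_i-j_\alpha$, the restriction of $G_\bn$ to $\cB_i$ is $F_\bj$.

The proofs of Lemma \ref{L:glue}(i)--(iii) use only this fact and the independence of the blocks. They therefore hold for $G_\bn$, with these multi-indices as the $i$-th window. The divergence proof in Theorem \ref{T:main}(i) uses only those three statements, and it gives $x\ge0$ with $\mu(x)\le\xi$ and $\limsup_\bn\|qG_\bn(x)q\|=\infty$ for every projection $q\ne0$. The claim follows from (\ref{e:dom}).
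\end{proof}

\end{document}
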